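# Constraint Satisfaction Problems with Locally Finite Transitive Templates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the constraint satisfaction problems of all locally finite structures with a transitive automorphism group, with no restriction on growth or geometry. We show that such a CSP is NP-hard unless the core of the template consists of three layers: fibres with a Maltsev polymorphism, a free abelian group with a coordinatewise max polymorphism, and a quotient on which the constraints leave no choice. We deduce that the CSP of every such core with a polynomial-time presentation is NP-complete or in NP ∩ coAM. Over every finitely generated group, the CSP of a locally finite invariant expansion of the Cayley graph is NP-hard or equivalent to its restriction to instances of bounded treewidth. For these expansions we obtain a P versus NP-complete dichotomy over hyperbolic groups, polycyclic groups, rational matrix groups and mapping class groups. For arbitrary groups such a dichotomy is unlikely: we construct a template, over a group with polynomial-time word problem, whose CSP is equivalent to integer factorisation.

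## 1. Introduction

For a relational structure $\Gamma$, the *template*, $\mathrm{CSP}(\Gamma)$ asks whether a given finite structure has a homomorphism to $\Gamma$. For finite templates this problem is in P or NP-complete, by the theorem of Bulatov [7] and Zhuk [20]. Most work on infinite templates assumes $\omega$-categoricity. Bodirsky, Dalmau, Martin, Mottet and Pinsker [4] proposed a second finiteness condition, *local finiteness*, and treated the locally finite templates definable in $(\mathbb Z;\mathrm{succ})$. Apart from templates with a finite core, they found that variants of max and min account for all tractable cases.

The classification was extended to the reducts of $(\mathbb Z;<)$ by Bodirsky, Martin and Mottet [5]. Pieper [18] corrected and simplified that proof, and also classified the reducts of the triangular lattice graph and of the regular trees. These later results allow relations that are not locally finite, but each concerns particular base structures.

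Here we keep only two properties of the templates in [4]: they are locally finite, and their automorphism group is transitive. This class contains every Cayley graph of finite degree, and it has tractable members of exponential growth. For example, take the labelled Cayley graph of $\mathbb Z\wr\mathbb Z$ and add the relation $x^{-1}y\in\{1,a\}$, where $a$ increments a lamp. An instance becomes a system of difference constraints for each lamp. Over $\mathbb Z_2\wr\mathbb Z$ the same relation gives linear equations. Our main result says that in the entire class these two mechanisms are the only ways to avoid NP-hardness.

Every template in the class is homomorphically equivalent to a core in the class (Proposition 7). We call the core *tame* if the finite-domain tractability criterion holds on all finite subalgebras of its powers (Definition 9).

**Theorem 1.** *Let $\Delta$ be a locally finite transitive core and let $G=\mathrm{Aut}(\Delta)$. If $\Delta$ is not tame, then $\mathrm{CSP}(\Delta)$ is NP-hard. If $\Delta$ is tame, then $G$ has normal subgroups $K\le N$ with the following properties.*

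1. *$K$ contains the vertex stabilisers and is a directed union of compact open subgroups. Some polymorphism of $\Delta$ is a Maltsev operation on every $K$-orbit.*
2. *$N/K$ is free abelian, with a basis that $G$ permutes up to inversion. When the set of $K$-orbits is identified with $G/K$, some binary polymorphism induces the coordinatewise maximum on every coset of $N/K$.*
3. *Any two tuples in a relation of $\Delta$ have images in $G/N$ that are left translates of each other.*

If $\Delta$ is finite, the proof gives $K=G$. So a finite transitive core has a Maltsev polymorphism or an NP-complete CSP, and the algorithm of Bulatov and Dalmau [9] solves all tractable cases. This confirms the expectation in [4] that the transitive case is easier than the general finite-domain dichotomy. We do not use that dichotomy.

For infinite templates a complexity bound needs some access to the template. A *polynomial-time presentation* lets us list the neighbours of a vertex and compute a unique label for it (Section 2).

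**Theorem 2.** *Let $\Delta$ be a locally finite transitive core with a polynomial-time presentation. Then $\mathrm{CSP}(\Delta)$ is in $\mathrm{NP}\cap\mathrm{coAM}$ if $\Delta$ is tame, and NP-complete otherwise.*

Unless the polynomial hierarchy collapses [6], tameness is therefore the exact boundary of NP-hardness for these cores.

Let $G$ be a finitely generated group. A *distance template over $G$* is a locally finite structure on $G$ that is invariant under left multiplication and has the relation $y=xs$ for each generator $s$. It is automatically a transitive core.

**Theorem 3.** *Let $\Delta$ be a distance template over a finitely generated group. If $\Delta$ is not tame, then $\mathrm{CSP}(\Delta)$ is NP-hard. Otherwise there is a $k$ such that $\mathrm{CSP}(\Delta)$ is polynomial-time Turing equivalent to its restriction to instances of treewidth at most $k$.*

The instances needed are cycles of fixed gadgets. They are instances of the acyclic graph word problem [13], a relative of the subset sum problem in groups [17].

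**Corollary 4.** *Suppose that $G$ has no infinite locally finite normal subgroup and no free abelian subgroup of infinite rank. Then the CSP of a distance template over $G$ is NP-hard or polynomial-time Turing equivalent to the word problem of $G$. In particular, it is in P or NP-complete if $G$ is hyperbolic, polycyclic, a finitely generated subgroup of $\mathrm{GL}_n(\mathbb Q)$, or the mapping class group of a compact surface.*

The last theorem explains why Theorems 2 and 3 do not assert membership in P.

**Theorem 5.** *There is a tame distance template, over a group with word problem in P, whose CSP is polynomial-time Turing equivalent to integer factorisation. Relative to a suitable oracle, there is a tame distance template with a polynomial-time presentation whose CSP is not in BPP.*

The proofs rest on the observation that the polymorphisms of a core act on its automorphism group. We use the group law to analyse the resulting algebra in Sections 3–5. Sections 6 and 7 contain the algorithms, and Section 8 proves Theorem 5.

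## 2. Preliminaries

Signatures are finite and relational. Connectivity, distance and local finiteness refer to the Gaifman graph. A structure is a *core* if all its endomorphisms are automorphisms. We abbreviate "primitive positive" to pp. A relation on a structure is *bounded* if it is a finite union of orbits of the automorphism group.

A *polymorphism* of $\Delta$ is a homomorphism $\Delta^k\to\Delta$. An operation $f$ is

- *idempotent* if $f(x,\dots,x)=x$;
- *cyclic* if it has arity at least two and is invariant under cyclic shifts of its arguments;
- *Maltsev* if $f(x,y,y)=f(y,y,x)=x$.

Subalgebras are non-empty. A subalgebra $B$ *absorbs* an algebra $A$ if $f(A,B)\cup f(B,A)\subseteq B$ for some binary term operation $f$. This is the binary case of absorption in [2].

**Theorem 6** ([2, 10]). *A finite idempotent algebra has a cyclic term operation if and only if none of its subalgebras has a two-element quotient on which all operations are projections.*

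In a *polynomial-time presentation*, vertices are denoted by strings, called codes, and there are two polynomial-time algorithms. Given a code of $x$, the first lists the tuples of the relations that contain $x$, using codes that are longer by at most a constant. The second computes a *label*, and two codes have the same label exactly when they denote the same vertex. A polynomial-time normal form for a group gives such a presentation for its distance templates.

We use three standard facts about AM. Private coins may be used [16]. For a set of strings with membership in NP and a given number $n$, there is an AM protocol that accepts if the set has at least $2n$ elements and rejects if it has at most $n$ [16]. Finally, oracles from $\mathrm{AM}\cap\mathrm{coAM}$ add no power to AM, because the prover can announce and prove the answers.

## 3. Endomorphisms and Hardness

This section reduces the problem to cores and establishes the hardness part of Theorem 1. The compactness arguments are in the style of [3] and [4].

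**Proposition 7.** *Every locally finite transitive structure $\Gamma$ is homomorphically equivalent to a connected locally finite transitive core.*

*Proof.* The components of $\Gamma$ are isomorphic, so assume that $\Gamma$ is connected. Fix a vertex $o$. Endomorphisms do not increase distances, so those fixing $o$ form a compact monoid under pointwise convergence.

Call a tuple $t$ *stable* if for every endomorphism $e$ there is an endomorphism $e'$ with $e'e(t)=t$. Subtuples and endomorphic images of stable tuples are stable. The images of any tuple fall into finitely many orbits, and an image that is maximal in the preorder "can be mapped to" is stable. Apply this to larger and larger balls. By compactness, the endomorphisms that fix $o$ and map all tuples to stable tuples form a non-empty compact semigroup. It therefore contains some $\rho$ with $\rho^2=\rho$.

Let $\Delta$ be the connected structure induced on $\rho(\Gamma)$, and let $h\in\mathrm{End}(\Delta)$. Every tuple $t$ of $\Delta$ is stable, so $\rho e'h(t)=t$ for some $e'\in\mathrm{End}(\Gamma)$. By compactness $h$ has a left inverse. Hence $\mathrm{End}(\Delta)$ is a group. It is transitive because it contains the restriction of $\rho g$ for every $g\in\mathrm{Aut}(\Gamma)$. ∎

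From now on $\Delta$ is a locally finite transitive core, and so is connected. Let $G=\mathrm{Aut}(\Delta)$, let $o$ be a vertex, and let $U$ be its stabiliser. The stabilisers of tuples are compact open subgroups of $G$ and form a neighbourhood base at $1$.

**Lemma 8.** *A non-empty bounded relation $R$ that is preserved by all polymorphisms is pp-definable. If $\Delta$ is infinite, the definition can be chosen connected.*

*Proof.* Write representatives of the $n$ orbits in $R$ as the rows of a matrix with columns $c_1,\dots,c_k\in\Delta^n$. Then $R$ consists of the tuples $(f(c_1),\dots,f(c_k))$ for $n$-ary polymorphisms $f$. If $\Delta$ is finite, this is a pp-definition.

If $\Delta$ is infinite, all $c_i$ lie in one component $C$ of $\Delta^n$. Otherwise we could compose $f$ with arbitrary automorphisms on one component, and $R$ would not be bounded. Every homomorphism $C\to\Delta$ extends to a polymorphism. By König's lemma, the homomorphisms from a large enough finite connected part of $C$ already send $(c_1,\dots,c_k)$ into $R$. This part gives the definition. ∎

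Let $f$ be a $k$-ary polymorphism and $x\in G^k$. The map $v\mapsto f(x_1v,\dots,x_kv)$ is an endomorphism, and hence an element $f(x)$ of $G$. The *twist*
$$f_x(v_1,\dots,v_k)=f(x)^{-1}f(x_1v_1,\dots,x_kv_k)$$
is an idempotent polymorphism. For $y\in G^k$ or $y\in\Delta^k$ we have
$$f(x_1y_1,\dots,x_ky_k)=f(x)\,f_x(y).\tag{1}$$

We regard both $\Delta$ and $G$ as algebras whose *operations* are the idempotent polymorphisms. Each map $g\mapsto gv$ is then a homomorphism. Identity (1) has the following consequences.

- Right translations are automorphisms of the algebra $G$.
- Products, inverses and left translates of subalgebras of $G$ are subalgebras. For inverses, use $f(x^{-1})f_{x^{-1}}(x)=1$.
- If $S$ is a subalgebra, then $f(x_1S,\dots,x_kS)\subseteq f(x)S$. If $S$ is also a subgroup, its left cosets form a congruence.
- If $R$ is a subalgebra of $G^n$ or $\Delta^n$, then $\{(g,gr):g\in G,\ r\in R\}$ is preserved by all polymorphisms.

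**Definition 9.** $\Delta$ is *tame* if every finite subalgebra of every power $\Delta^n$ has a cyclic operation.

**Proposition 10.** *If $\Delta$ is not tame, then $\mathrm{CSP}(\Delta)$ is NP-hard.*

*Proof.* By Theorem 6, some finite $B\le\Delta^n$ has a homomorphism $h$ onto the algebra of projections on $\{0,1\}$. The triples in $B^3$ with exactly one entry in $h^{-1}(1)$ form a subalgebra $R$. Let the tuple $d$ list all vertices that occur in $B$. By (1) and Lemma 8, the relation $\{(gd,gr):g\in G,\ r\in R\}$ is pp-definable.

Translate each clause of an instance of positive 1-in-3-SAT into this relation, using the same variables for $d$ in all clauses. Any solution can be moved by an automorphism so that these variables take the value $d$. Hence the reduction is correct. ∎

**Convention.** In Sections 4–7 we assume that $\Delta$ is tame.

## 4. Subgroups and Steps

Let $\mathcal S$ be the set of compact open subalgebras of $G$. Let $\mathcal L$ be the set of subgroups in $\mathcal S$; it contains the stabilisers of tuples. A *cover* of $L\in\mathcal L$ is a minimal member of $\mathcal L$ properly containing $L$.

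A *section* is a group $P/D$, where $D\trianglelefteq P$ are open subgroups and subalgebras of $G$. It inherits the operations and identity (1). A subset of a section is *small* if it is the image of some $S\in\mathcal S$ with $S\subseteq P$. Small sets are finite. They are closed under products, inverses, translations and passing to subalgebras, and hence under non-empty intersections. Each small set has a cyclic operation, since it is a quotient of $Sd\le\Delta^n$ for a tuple $d$ with stabiliser in $D$.

An *atom* is a subgroup that is minimal among the small sets with at least two elements. An element $a$ is a *step* if $\{1,a\}$ is small and $a^2\ne1$. A step $a$ is *positive* if for every $n$ some binary operation maps $(a^i,a^j)$ to $a^{\max(i,j)}$ whenever $|i-j|\le n$. A *box* in a free abelian group with a given basis is a finite set that is a product of intervals.

Our goal in this section is the following theorem.

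**Theorem 11.**

1. *We have $HL=LH$ for all $H,L\in\mathcal L$, and every member of $\mathcal L$ is normal in its covers. In particular, $K:=\bigcup\mathcal L$ is an open normal subgroup and a subalgebra.*
2. *The steps of $G/K$ generate a free abelian normal subgroup $Z$. Choosing one step from each pair $a,a^{-1}$ gives a basis. Each pair contains a positive step, and conjugates of positive steps are positive.*
3. *Fix any basis of positive steps. On each finite subset of $Z$, the coordinatewise maximum is induced by an operation. So is every* selection, *which takes prescribed coordinates from its first argument and the others from its second.*
4. *Every small subset of $G/K$ is a translate of a box in $Z$.*

We begin with three lemmas that hold in every section.

**Lemma 12.** *A minimal small set $A$ with $|A|\ge2$ and $1\in A$ is an atom or equals $\{1,a\}$ for a step $a$.*

*Proof.* For distinct $x,y\in A$, the set $A\cap xA^{-1}y$ contains $x$ and $y$. Thus $A=xA^{-1}y$. If $|A|\ge3$ and $1\ne b\in A$, choose $x\in A\setminus\{1,b\}$. Then $A=xA^{-1}b=Ab$, so $A$ is a subgroup. The case $|A|=2$ is clear. ∎

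Call a small set with two elements an *edge*.

**Lemma 13.** *Let $a$ be a step, and let $c$ be a $k$-ary operation that is cyclic on $\{1,a\}$.*

1. *For some $x\in\langle a\rangle^k$, the operation $f(u,v)=c_x(v,u,\dots,u)$ satisfies exactly one of $f(1,a)=1$ and $f(1,a^{-1})=1$.*
2. *The order of $a$ is infinite.*
3. *There is no $b$ such that $\{1,b\}$ and $\{a,b\}$ are both edges.*

*Proof.* (1) Write $\langle a\rangle$ additively, as $\mathbb Z$ or as $\mathbb Z_n$ with $n\ge3$, and let $e_i$ be the unit vectors. By (1), $c(x+\varepsilon)-c(x)\in\{0,1\}$ for $\varepsilon\in\{0,1\}^k$. Put $\delta(x)=c(x+e_1)-c(x)$. We need an $x$ with $\delta(x)\ne\delta(x-e_1)$.

Suppose there is none. Then $c(x+\varepsilon+te_1)-c(x+te_1)$ is an arithmetic progression in $t$ with difference $\delta(x+\varepsilon)-\delta(x)$. It stays in $\{0,1\}$, so the difference is $0$. Thus $\delta$ is constant. By cyclicity, raising any argument within $\{0,1\}^k$ raises $c$ by $\delta$. Now $\delta=0$ contradicts idempotence, and $\delta=1$ gives $c(e_1+e_2)=2\notin\{0,1\}$.

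(2) Let $\varphi(v)=f(1,v)$. For every edge $\{y,z\}$, identity (1) gives $\varphi(y)^{-1}\varphi(z)\in\{1,y^{-1}z\}$. In the first case we say that the edge *collapses*. If $a$ had finite order $n$, the number of non-collapsing edges $\{a^i,a^{i+1}\}$ would be divisible by $n$. So all or none of them would collapse, contradicting part 1.

(3) Suppose that $\{y,z\}$ collapses in a triangle of edges on $y,z,w$. Then $\varphi(y)^{-1}\varphi(w)$ lies in $\{1,y^{-1}w\}\cap\{1,z^{-1}w\}=\{1\}$, so the whole triangle collapses. If $b$ exists, put $d=a^{-1}b$. The sets $\{1,a,b\}$, $\{1,b,d\}$ and $\{1,d,a^{-1}\}$ are triangles: the last is a translate of the first, and $\{b,d\}=\{1,a^{-1}\}b$. So $\{1,a\}$ collapses if and only if $\{1,a^{-1}\}$ does, contradicting part 1. ∎

**Lemma 14.** *Any two steps commute, and distinct atoms commute elementwise.*

*Proof.* Let $a,b$ be steps with $ab\ne ba$. Then $T=\{1,a,b\}$ is small, being the intersection of $\{1,a\}\{1,b\}$ and $\{1,b\}\{1,a\}$. So $T\cap aT^{-1}b=\{a,b\}$ is an edge, contradicting Lemma 13(3).

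Let $A,B$ be distinct atoms, so that $A\cap B=1$. Suppose that $AB\ne BA$. If $ab\in BA$ for some $1\ne a\in A$ and $1\ne b\in B$, then minimality gives $A\cap BAb^{-1}=A$. It then gives $B\cap a'^{-1}BA=B$ for all $a'\in A$, and so $AB=BA$. Hence $T:=AB\cap BA$ equals $A\cup B$.

It follows that $T\cap aTb=\{a,b\}$ is an edge for all $1\ne a\in A$ and $1\ne b\in B$. If $a,a'\in A\setminus\{1\}$ were distinct, then
$$A\cap\{1,a^{-1}b\}\{1,b^{-1}a'\}=\{1,a^{-1}a'\}$$
would contradict the minimality of $A$. So $A=\{1,a\}$, and likewise $B=\{1,b\}$. Then $ab$ is a step and $\{1,a,ab\}$ is a triangle, contradicting Lemma 13(3).

Thus any two atoms permute. For $g\in AB$, the small subgroup $A\cdot gAg^{-1}$ lies between $A$ and $AB$. It equals one of them, since it meets $B$ in $1$ or $B$. If it equals $AB$, then $AB=AgA$, which forces $g\in A$ and is absurd. So $A$ is normal in $AB$. The same holds for $B$, and hence $A$ and $B$ commute. ∎

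**Lemma 15.** *Every $L\in\mathcal L$ is normal in each of its covers $M$.*

*Proof.* Pass to the finite section $M/D$, where $D$ is the intersection of the $M$-conjugates of $L$. We must show that $L$ becomes trivial. There are no steps in a finite group. So if $L$ is non-trivial, it contains an atom $B$ by Lemma 12.

The product $E$ of all atoms is a small normal subgroup. It is not contained in $L$, so $M=LE$. Since $E$ normalises $B$, all conjugates of $B$ lie in $L$. This contradicts the choice of $D$. ∎

**Proof of Theorem 11.** *Part 1.* Two covers of $D\in\mathcal L$ normalise $D$ by Lemma 15. They become atoms in the section that they generate modulo $D$, so they permute by Lemma 14.

For arbitrary $H,L\in\mathcal L$, choose chains of covers $(H_i)$ and $(L_j)$ from $H\cap L$ to $H$ and to $L$. We show by induction on $i+j$ that $H_iL_j$ is a subgroup. This is clear if $i=0$ or $j=0$. Otherwise, by Dedekind's law, each of $H_iL_{j-1}$ and $H_{i-1}L_j$ equals or covers $H_{i-1}L_{j-1}$. So they permute, and their product is $H_iL_j$.

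*The group $G/K$ has no atoms.* Suppose that $1\in S\in\mathcal S$ and that the image of $S$ is a finite group. Choose a finite $F\subseteq S$ and $H\in\mathcal L$ with $S\subseteq FH$. The group $\langle F\rangle\cap K$ has finite index in $\langle F\rangle$, so it is finitely generated, and we may assume that it lies in $H$. Then $H$ has finitely many conjugates under $\langle F\rangle$. If $H'$ is their product, then $\langle F\rangle H'$ is a compact group containing $S$. Hence $\langle S\rangle\in\mathcal L$ and $S\subseteq K$.

*Parts 2 and 3.* By Lemma 14, $Z$ is abelian, and it is clearly a normal subgroup and a subalgebra. Let $\Lambda$ contain one step from each inverse pair. Take distinct $a,b\in\Lambda$, an operation $c$, and $\varepsilon,\varepsilon'\in\{0,1\}^k$. For $x\in Z^k$ we can evaluate $c(xa^\varepsilon b^{\varepsilon'})$ in two orders. This gives $a^\alpha b^\beta=b^{\beta'}a^{\alpha'}$ with exponents in $\{0,1\}$, and therefore $\alpha=\alpha'$. Consequently,
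$$\text{the action of }c_x\text{ on }\langle a\rangle\text{ depends only on }x\text{ modulo }\langle\Lambda\setminus\{a\}\rangle^k.\tag{2}$$

Let $\Lambda'\subseteq\Lambda$ be finite, and let $c$ be cyclic on $\prod_{a\in\Lambda'}\{1,a\}$. Twist $c$ by the product of the tuples from Lemma 13(1). By (2), we obtain one binary operation $f$ that has the property in Lemma 13(1) for all $a\in\Lambda'$. After inverting some of these steps we have, additively, $f(0,1)=1$ and $f(0,-1)=0$ on each $\langle a\rangle$.

Thus $f(u,v)=u+\varphi(v-u)$, where $d<\varphi(d)\le0$ for $d<0$ and $1\le\varphi(d)\le d$ for $d>0$. With $n$ iterations in each case, put
$$h(u,v)=f(u,f(u,\dots f(u,v)\dots)),\qquad g(u,v)=h(\dots h(h(u,v),v)\dots,v).$$
Let $|u-v|\le n$. Then $h(u,v)=u$ if $v\le u$, and $u<h(u,v)\le v$ otherwise. So $g(u,v)=\max(u,v)$. Hence every inverse pair contains a positive step. Twisting by $(y,y)$ shows that positivity is preserved under conjugation by $y$.

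For $0<m<n$, the twists of $g$ by $(1,a^m)$ and $(1,a^{-m})$ are different projections on $\{1,a\}$. By (2), $a^m\notin\langle\Lambda\setminus\{a\}\rangle$. So $\Lambda$ is a basis, and by (1) and (2) all operations act coordinatewise on $Z$. Twisting $g$ by $(1,z)$, where $z$ has large coordinates of prescribed signs, gives every selection on a given box. For any positive basis, selections then combine the maxima of the individual coordinates into one operation.

*Part 4.* A small subset of $Z$ is closed under selections, so it is the product of its projections. Each projection is closed under the twists $\max(u,v-j)$ for $j\ge0$, so it is an interval.

It remains to show that no small set meets two cosets of $Z$. Let $S$ be a minimal counterexample, and let $x,y\in S$ lie in different cosets. Write $S\cap xZ=xA$ and $S\cap yZ=yB$ with boxes $A$ and $B$. By minimality $S=xS^{-1}y=yS^{-1}x$. This gives $B=A^{-1}$, so $A$ and $B$ have the same side lengths. If the side in direction $a$ had positive length, then $S\cap Sa$ would be a smaller counterexample. So $S$ meets each coset at most once, and $S$ is minimal among all small sets with at least two elements. There are no atoms, so by Lemma 12 it lies in one coset of $Z$, a contradiction. ∎

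## 5. The Maltsev Fibres

Write $\pi$ both for the quotient map $G\to G/K$ and for the map $\Delta\to G/K$ given by $go\mapsto gK$. A *fibre* of $S\in\mathcal S$ is a non-empty intersection of $S$ with a coset of $K$. A *slice* of a relation is a non-empty set obtained by fixing the values in some of its coordinates. In this section we prove the following.

**Theorem 16.**

1. *Let $R$ be a compact open subalgebra of $K^n$. All slices obtained by fixing the same set of coordinates have the same Haar measure.*
2. *For $D\le M$ in $\mathcal L$, the algebra $M/D$ has a Maltsev operation. Every fibre is a coset of a member of $\mathcal L$.*
3. *If $A$ and $B$ are fibres of $S$ and $T$, then $AB$ is a fibre of $ST$.*

By taking preimages, part 1 also applies to the sizes of slices in finite subalgebras of products of $K$-orbits, or of quotients $M/D$. We refer to it as *uniformity*.

**Lemma 17.** *Let $B\subseteq A$ be compact open subalgebras of $K^n$. If $B$ absorbs $A$, then $B=A$.*

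*Proof.* Choose $D\le M$ in $\mathcal L$ such that $A\subseteq M^n$ and both sets are unions of left cosets of $D^n$. A chain of covers from $D$ to $M$ gives a chain of congruences on $M^n$, in which one coordinate is refined by one cover at a time.

Suppose that $a\in A\setminus B$. Restrict to the last class of $a$ in this chain that meets $B$, and pass to the next quotient. We obtain a proper absorbing subalgebra of a subalgebra of some $xL'/L$, where $L'$ covers $L$. By Lemma 12, the only proper subalgebras of $xL'/L$ are singletons. So a singleton absorbs $xL'/L$, through some operation $f$. Right translations by $L'$ act transitively by automorphisms, so all singletons absorb through $f$. But then $b=f(b,b')=b'$ for all $b,b'\in xL'/L$, a contradiction. ∎

**Lemma 18.** *Let $R\le K^n\times K$ be compact open, and let $L'$ cover $L$. Say that $(c,x)\in R$* branches *if $(c,xh)\in R$ for some $h\in L'\setminus L$. Then all elements of $R$ branch or none does.*

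*Proof.* Let $\hat R=\{(g,gc,gx):g\in G,\ (c,x)\in R\}$ and $A=\{r:(r,1)\in\hat R\}$. The compact open subalgebra $A$ is in bijection with $R$ through $r=(x^{-1},x^{-1}c)$. Moreover, $(r,h)\in\hat R$ if and only if $(c,xh)\in R$.

Let $B\subseteq A$ correspond to the branching elements, and suppose that $B\ne\emptyset$. The proper subalgebras of $L'/L$ are singletons. So $r\in B$ if and only if every coset of $L$ in $L'$ contains an $h$ with $(r,h)\in\hat R$. Hence $B$ is a compact open subalgebra.

Let $t$ be a $k$-ary operation that is cyclic on $L'/L$. Call a position *sensitive* at a point of $(L'/L)^k$ if changing that argument alone can change the value of $t$. Some point has two sensitive positions. Otherwise, take an axis-parallel line on which $t$ is not constant. Every adjacent parallel line carries the same values, so $t$ depends on only one argument, which is impossible. Let $e\in L'^k$ represent such a point, with sensitive positions $i\ne j$.

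Let $r=(r_1,\dots,r_k)\in A^k$ with $r_i\in B$. Choose $e'\in L'^k$ differing from $e$ only at position $i$, such that $t(e')\notin t(e)L$ and $(e_ir_i,e'_i)\in\hat R$. Applying $t$ to the tuples $(e_lr_l,e'_l)\in\hat R$ gives $(t(e)t_e(r),t(e'))\in\hat R$. Translating by $t(e)^{-1}$ shows that $t_e(r)\in B$.

The same holds if $r_j\in B$. So $B$ absorbs $A$, through the operation obtained from $t_e$ by identifying all arguments except the $i$-th. Lemma 17 gives $B=A$. ∎

Fix a positive basis of $Z$, and order each coset $Zg$ coordinatewise. For a compact open $R\le G^n$, the set $\pi(R)$ has a greatest element by Theorem 11. Let $R^{\rm top}$ be its preimage in $R$.

**Lemma 19.** *If $\pi$ is constant on $R$ in each coordinate from a set $W$, then $R$ and $R^{\rm top}$ have the same projection to $W$. The same holds for finite subalgebras of $\Delta^n$.*

*Proof.* The subalgebra $R^{\rm top}$ absorbs $R$ through an operation that induces the maximum. Project to $W$, translate on the right into $K^W$, and apply Lemma 17. For $\Delta^n$, take preimages in $G^n$. ∎

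**Proof of Theorem 16.** *Part 1.* First let one coordinate be free, and choose $D\le M$ as in Lemma 17. By Lemma 18, the number of $D$-cosets in any slice is the product of the indices of those covers in a chain from $D$ to $M$ at which $R$ branches. The general case follows by applying this to successive projections of $R$.

*Part 2.* Write $R(c)$ for a slice. Apply part 1 to $\{(c,c',x):x\in R(c)\cap R(c')\}$. A non-empty intersection $R(c)\cap R(c')$ then has the same measure as $R(c)$ and $R(c')$. So any two slices are equal or disjoint.

Now evaluate all ternary operations of $M/D$ on the triples $(x,y,y)$ and on the triples $(x,x,y)$. The resulting relation contains the pairs of functions $(x,x)$, $(y,x)$ and $(y,y)$. Hence it contains $(x,y)$, which gives a Maltsev operation.

If $S\in\mathcal S$ and $S\subseteq M$, the relation $x^{-1}y\in S$ on $M$ shows that the sets $xS$ are equal or disjoint. So $S$ is a coset. Every fibre is a translate of such a set.

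*Part 3.* Let $F$ be a fibre of $ST$. Lemma 19, applied to $\{(s,z):s\in S,\ z\in sT\cap F\}$, gives
$$F=A^*B^*,\tag{3}$$
where $A^*$ is the greatest fibre of $S$ such that $A^*T$ meets $F$, and $B^*$ is a fibre of $T$.

We claim that the groups $AA^{-1}$ and $A^{-1}A$ do not depend on the choice of the fibre $A$ of $S$. Since $\pi(S)$ is a translate of a box, it suffices to compare adjacent fibres. After restricting and translating, we have $S=H\cup aH_1$, where $H,H_1\in\mathcal L$ and $\pi(a)$ is a positive step. Choose the basis to contain $\pi(a)$.

For $g\in K$, equation (3) for $S^{-1}$ and $gS$ gives
$$H_1a^{-1}gaH_1\subseteq HgH.$$
With $g=1$ we get $H_1\subseteq H$. With $g\in aHa^{-1}$ we see that $HgH$ meets $H$, so $aHa^{-1}\subseteq H$. Equation (3) for $S$ and $S^{-1}$ gives $H\subseteq aH_1a^{-1}$. Together these inclusions imply $H=H_1=aHa^{-1}$, proving the claim.

Now let $F$ be the fibre containing $AB$. The set $AB$ is a disjoint union of
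$$[(A^{-1}A)(BB^{-1}):BB^{-1}]$$
left cosets of $B^{-1}B$. By the claim, $F=A^*B^*$ is a union of equally many cosets of the same group. So $AB=F$. ∎

**Proof of Theorem 1.** Hardness is Proposition 10. In the tame case let $N=\pi^{-1}(Z)$. Item 3 follows by applying Theorem 11(4) to the sets $\{g:(o,go)\in R\}$, where $R$ is a binary projection of a relation of $\Delta$.

Theorems 11 and 16 give the polymorphisms in items 1 and 2 on any finite set of arguments, which suffices if $\Delta$ is finite. Suppose that $\Delta$ is infinite. Each argument tuple in question has its entries in a finite subalgebra of $\Delta$. As in Lemma 8, it therefore lies in the component of the diagonal of $\Delta^k$. The restrictions of idempotent polymorphisms to that component form a compact set, so we can pass to a limit. ∎

## 6. Reduction to Flat Instances and Cycles

The *shape* of a tuple $t$ is $(\pi(t_1)^{-1}\pi(t_j))_j$. A relation is *flat* if all its tuples have the same shape. Every bounded pp-definable relation splits by shape into finitely many *flat parts*, and these are pp-definable by Lemma 8.

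We identify a non-empty bounded pp-definable binary relation $R$ with the set $\{g:(o,go)\in R\}$. The sets that arise are exactly the $S\in\mathcal S$ with $USU=S$. Composition corresponds to the product, and flat parts correspond to fibres.

Close the set of non-empty relations of $\Delta$ under flat parts and under projections to ordered pairs of coordinates. If $\sigma,\sigma'$ are shapes of one of these finitely many relations, then $\sigma'_j\sigma_j^{-1}\in Z$. All these elements are generated by a finite set $\Lambda_0$ of positive steps. For $a\in\Lambda_0$, choose $S_a=US_aU\in\mathcal S$ with $1\in S_a$ and $\pi(S_a)=\{1,a\}$. Add its fibre $A_a$ over $a$, and $A_a^{-1}$, to the list of relations. Call the resulting set $\mathcal R$. We consider two problems.

- $\mathrm{Flat}$ is the CSP for the flat relations in $\mathcal R$.
- $\mathrm{Cyc}$ asks, for given binary relations $S_1,\dots,S_n\in\mathcal R$, whether $1\in S_1\cdots S_n$.

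**Theorem 20.** *$\mathrm{CSP}(\Delta)$ can be solved in polynomial time with oracles for $\mathrm{Flat}$ and $\mathrm{Cyc}$.*

The problem resembles the CSP over finite semilattices of Maltsev blocks [8]. Here the semilattice and the blocks may be exponentially large, and we rely on the product structure of $Z$.

Let $X_0$ be an instance over $\mathcal R$ with variable set $V$, whose incidence graph is a tree. By transitivity it remains satisfiable when every constraint is replaced by any one of its flat parts. Fix such a choice, with a solution $x^0$, and put $g_v=\pi(x^0_v)$. Every solution of $X_0$ has a translate $x$ such that
$$p_v:=\pi(x_v)g_v^{-1}\in Z\quad\text{for all }v.$$
We call $p$ the *profile* of $x$, and write $Z$ additively. If $x^0$ has shape $\sigma$ and $x$ has shape $\sigma'$ on a constraint $(v_1,\dots,v_k)$, then
$$p_{v_j}-p_{v_1}=g_{v_1}\sigma'_j\sigma_j^{-1}g_{v_1}^{-1}.\tag{4}$$

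**Lemma 21.** *With an oracle for $\mathrm{Flat}$, one can express all the elements (4) in polynomial time as integer vectors over a set $\Lambda_X$ of $O(|X_0|)$ independent positive steps.*

*Proof.* The elements (4) are fixed combinations of the positive steps $g_vag_v^{-1}$ with $a\in\Lambda_0$. So it suffices to test whether $g_uag_u^{-1}=g_vb^{\pm1}g_v^{-1}$.

Let $F$ be the product of the binary projections of the chosen flat parts along the path from $u$ to $v$. The equation says that $A_aFA_b^{\mp1}F^{-1}\subseteq K$. By Theorem 16(3), this set is a fibre of $S_aFS_b^{\mp1}F^{-1}$, which contains $1$. So the equation holds if and only if $1\in A_aFA_b^{\mp1}F^{-1}$. This is an instance of $\mathrm{Flat}$. ∎

After a further translation we may assume that all profiles lie in $\langle\Lambda_X\rangle^V$. A profile then has one *component* in $\mathbb Z^V$ for each $\lambda\in\Lambda_X$.

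**Proof of Theorem 20.** We may assume that the input is connected and uses no empty relation. By splitting variables, write it as a tree $X_0$ together with a list of equalities between variables. Let $X_j$ consist of $X_0$ and the first $j$ equalities, and let $P_j$ be its set of profiles.

A profile determines a flat part of each constraint, so one $\mathrm{Flat}$ query decides membership in $P_j$. By Theorem 11(3), $P_j$ is the product of its components $P_{j,\lambda}$, and each component is closed under max.

For each equality $w=w'$, use $\mathrm{Cyc}$ to test whether the path from $w$ to $w'$ in $X_0$ can be closed up. If it cannot, reject. Otherwise, further queries find flat parts along the path that allow it to be closed. Adding the corresponding vectors (4) gives a vector $d$ such that $\pi(x_w)=\pi(x_{w'})$ if and only if $p_{w'}-p_w=d$.

We will use the following fact twice.

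> $(\ast)$ Let $Q$ be a subalgebra of $P_i$ that is constant at $v$ and at $v'$. If some solution of $X_i$ with profile in $Q$ has $x_v=x_{v'}$, then so does some solution with profile $\max Q$.

To prove it, consider the solutions with profile in $Q$ that take the given value $x_v$ at $v$. They form a finite subalgebra. It realises every profile in $Q$, since we may translate by $K$. Now apply Lemma 19.

Suppose that we know some $p\in P_j$ and that the next equality is $w=w'$, with vector $d$. Let
$$Q=\{q\in P_j:q_w=0,\ q_{w'}=d\}.$$
By $(\ast)$, $X_{j+1}$ is satisfiable if and only if $Q\ne\emptyset$ and $\max Q\in P_{j+1}$. So it suffices to compute $\max Q$ or to find that $Q$ is empty. We do this separately for each component $\lambda$. For $i\le j$ we can test membership in $P_{i,\lambda}$ by taking the other components from $p$.

Let $B=O(|X_0|)$ bound the differences between the entries of any vector in $P_{0,\lambda}$. Start with $u_w=0$, $u_{w'}=d_\lambda$, and $u_v=B$ for all other $v$. While $u\notin P_{j,\lambda}$, we find a variable $v$ such that $q_v<u_v$ for all $q\in P_{j,\lambda}$ with $q\le u$, and decrease $u_v$ by one. If $u_w$ or $u_{w'}$ decreases, or some entry falls below $-B$, then $Q$ is empty. Otherwise we reach the $\lambda$-component of $\max Q$ after polynomially many rounds. There are two cases in the search for $v$.

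*Case 1.* Each constraint of $X_0$, and the vector of each of the first $j$ equalities, imposes an explicit max-closed condition on the $\lambda$-component. Suppose that $u$ violates one of them. Then that condition has a variable $v$ at which no satisfying tuple below $u$ attains $u_v$. Indeed, otherwise the maximum of such tuples would agree with $u$. We choose this $v$.

*Case 2.* All these conditions hold, so $u\in P_{0,\lambda}$. Let $i<j$ be greatest with $u\in P_{i,\lambda}$, and let $v=v'$ be equality number $i+1$. Suppose that some $q\in P_{j,\lambda}$ has $q\le u$ and $q_v=u_v$. Then also $q_{v'}=u_{v'}$. Apply $(\ast)$ to the profiles in $P_i$ whose $\lambda$-component is at most $u$ and agrees with $u$ at $v$ and $v'$, and whose other components are those of $p$. This gives $u\in P_{i+1,\lambda}$, a contradiction. So $v$ has the required property. ∎

## 7. Classification

It remains to deal with $\mathrm{Flat}$ and $\mathrm{Cyc}$. We first treat arbitrary cores, and then distance templates.

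Suppose that $\Delta$ has a polynomial-time presentation. By Lemma 8 we can list the tuples through a vertex for every relation in $\mathcal R$. In particular, $\mathrm{CSP}(\Delta)$, $\mathrm{Flat}$ and $\mathrm{Cyc}$ are in NP. The next proof uses lower bounds on sets whose sizes have a known product, an idea used for groups by Babai [1].

**Proposition 22.** *If $\Delta$ has a polynomial-time presentation, then $\mathrm{Flat}\in\mathrm{coAM}$.*

*Proof.* Decompose a connected instance into $X_0,X_1,\dots$ as above, where $X_{i+1}$ adds the equality $w_i=w'_i$. The prover sends an index $j$ and a solution $x$ of $X_j$, and claims that $X_{j+1}$ is unsatisfiable.

For $i\le j$, let $N_i(v)$ be the number of solutions of $X_i$ that agree with $x$ at $v$. By flatness, there is an $M\in\mathcal L$ such that all these solutions, for all $v$, lie in $\prod_uMx_u$. The number of solutions of $X_i$ in this product is $|Mx_v|\,N_i(v)$. Hence $N_i(v)/N_{i+1}(v)$ does not depend on $v$.

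Let $T_i$ be the set of values at $w'_i$ of the solutions of $X_i$ that agree with $x$ at $w_i$. Let $Y$ be the set of solutions of $X_j$ that agree with $x$ at both $w_j$ and $w'_j$. Uniformity gives $N_i(w_i)=|T_i|\,N_{i+1}(w_i)$ for $i<j$, and $N_j(w_j)=|T_j|\,|Y|$. Therefore
$$N_0(w_j)=|Y|\cdot|T_0|\cdots|T_j|.$$
The verifier can compute the left side, because $X_0$ is a tree.

The projection of the solutions of $X_j$ to $(w_j,w'_j)$ is flat. So it is a left coset $C$ of the group $H=C^{-1}C$. The instance $X_{j+1}$ is satisfiable if and only if $C=H$. Write $x_{w_j}=go$. Then $T_j=gCo$, and $T':=gC^{-1}Co$ has the same size. The two sets are equal if $C=H$ and disjoint otherwise. Consequently,
$$Y\times T_0\times\dots\times T_{j-1}\times(T_j\cup T')$$
has $2N_0(w_j)$ elements if the claim is true, and $N_0(w_j)$ elements if it is false. With vertices replaced by their labels, membership in this set is in NP. The protocol of [16] completes the proof. ∎

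**Proposition 23.** *If $\Delta$ has a polynomial-time presentation, then $\mathrm{Cyc}\in\mathrm{coAM}$.*

*Proof.* Let $T=S_1\cdots S_n$. Choose fibres $A_i$ of $S_i$, and put $A=A_1\cdots A_n$, $P=TT^{-1}$ and $H=AA^{-1}$. By Theorem 16(3), $P^r\cap K=H$ for all $r\ge1$, and each fibre of $T$ is a right coset of $H$.

By Proposition 22 the verifier may use an oracle for $\mathrm{Flat}$. Lemma 21, applied to the path, then gives coordinates for the box $\pi(T)\pi(A)^{-1}$. Let $m$ be a sufficiently large constant multiple of $n^2$. To show that $1\notin T$, the prover chooses one of two tests.

*Test 1.* The prover gives a closed walk along the word $P^{2m}A$. The fibres it uses express $\pi(A)$ as an explicit vector in $Z$. The verifier accepts if the coordinates show that $1\notin\pi(T)$.

*Test 2.* As in the protocol for graph non-isomorphism [15], the verifier secretly chooses one of the words $P^m$ and $P^mA$. It walks from $o$ along this word, at each letter choosing a uniformly random fibre and then a uniformly random neighbour in that fibre. It sends the label of the endpoint, and accepts if the prover identifies the word.

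Suppose that $1\notin T$. If $P^m$ and $P^mA$ are disjoint, the prover always wins Test 2. Otherwise the closed walk for Test 1 exists, and $A\subseteq P^{2m+1}$. A fibre of $T$ over $1$ would then lie in $PA\cap K\subseteq H$, so it would equal $H$ and contain $1$. Hence there is no such fibre, and Test 1 succeeds.

Suppose that $1\in T$. Then Test 1 fails, and $A$ is a fibre of $P$. In Test 2, condition on the sequence of fibres used. For either word their product is a fibre $F$ of $P^{m+1}$, and by uniformity the endpoint is uniform on $Fo$. It therefore suffices to compare the images of the two distributions in $Z$.

These images are the distributions of $\xi$ and $\xi+\pi(A)$, where $\xi$ is a sum of independent uniform points of boxes. The coordinates of $\xi$ are independent. Each coordinate that varies on $\pi(P)$ has as an independent summand a sum of $m$ independent uniform variables on an interval with at least two points. That sum is unimodal with largest probability $O(m^{-1/2})$. So shifting the coordinate by one changes the distribution by $O(m^{-1/2})$ in total variation.

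Since $\pi(A)\in\pi(P)$ has $\ell_1$-norm $O(n)$, the two distributions are at distance $O(n/\sqrt m)\le1/10$. The prover wins with probability at most $0.55$, and repetition gives the required error bound. ∎

**Proof of Theorem 2.** Combine Proposition 10, Theorem 20, and Propositions 22 and 23. ∎

Now let $\Delta$ be a distance template over a group $G$. Its endomorphisms are exactly the left translations. So $\mathrm{Aut}(\Delta)=G$, $U=1$, and the members of $\mathcal L$ are finite. We have no efficient description of the Maltsev polymorphism, and the next lemma is a substitute for one.

**Lemma 24.** *Let $E$ be a finite section that is a product of atoms. Then every subalgebra of $E^n$ is a coset of a subgroup.*

*Proof.* By Lemma 14, $E$ is a direct product of atoms, both as a group and as an algebra. Let $R$ be a subalgebra of a product of atoms. After a right translation it contains $1$. By uniformity, each coordinate of $R$ is either free or determined by the earlier ones. So it suffices to show that every algebra homomorphism
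$$\chi\colon A_1\times\dots\times A_m\to A$$
between atoms with $\chi(1)=1$ is a group homomorphism.

On each axis-parallel line $\chi$ is constant or bijective, because the proper subalgebras of an atom are singletons. By uniformity, which of the two holds depends only on the direction of the line. Discard the constant directions.

We use two facts from commutator theory [12]. A Maltsev algebra with three pairwise complementary congruences is abelian. An abelian idempotent Maltsev algebra is the algebra of affine combinations in a module, with Maltsev operation $x-y+z$.

If $m\ge2$, the first fact applies to $A_1\times A_2$, with the kernels of the two projections and of $\chi$. So $A$ is abelian.

Suppose that $A$ is abelian. Its module is simple, so by Schur's lemma its automorphisms without fixed points are translations of the module. In particular this holds for the non-trivial right translations of the group $A$. Thus $xy^{-1}z=x-y+z$. The same holds in each $A_i\cong A$, and $\chi$ preserves this operation. So $\chi$ is a group homomorphism.

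Suppose that $A$ is not abelian, so that $m\le1$. Let $\alpha$ be an automorphism of the algebra $A$ that fixes $1$. By (1), $(g,y)\mapsto g\,\alpha(g^{-1}y)$ is a homomorphism $A^2\to A$. It depends on $y$, so it cannot depend on $g$. Comparing $g=1$ with $g=y$ gives $\alpha=\mathrm{id}$. Hence all automorphisms of $A$ are right translations. If $m=1$, then $\chi$ conjugates right translations to right translations, so it is a group homomorphism. The case $m=0$ is trivial. ∎

Choose $L\in\mathcal L$ containing all $t'_jt_j^{-1}$, where $t,t'$ are tuples of the same flat relation in $\mathcal R$ and $t_1=t'_1=1$. Let $\mathrm{Cyc}^+$ be the problem $\mathrm{Cyc}$ with the members of $\mathcal L$ below $L$ as additional relations.

**Proposition 25.** *For a distance template, $\mathrm{Flat}$ can be solved in polynomial time with an oracle for $\mathrm{Cyc}^+$.*

*Proof.* Write a connected instance as a tree with equalities, and compute words $x^0_v$ that solve the tree. Put
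$$H=\prod_{v\in V}x^0_vL(x^0_v)^{-1}\in\mathcal L.$$
Up to a left translation, every solution of the tree has the form $x_v=k_vx^0_v$ with $k\in H^V$. An equality $w=w'$ becomes $k_w^{-1}k_{w'}=c$, where $c=x^0_w(x^0_{w'})^{-1}$. Reject if $c\notin H$.

*Layers.* For $M\in\mathcal L$, let $\mathrm{rad}\,M$ be the intersection of the subgroups that $M$ covers, with $\mathrm{rad}\,1=1$. The lattice $\mathcal L$ is modular by Theorem 11(1). So $\mathrm{rad}\,M$ is the least $D$ such that $M$ is generated by $D$ and covers of $D$. It follows that $\mathrm{rad}(MM')\subseteq\mathrm{rad}\,M\cdot\mathrm{rad}\,M'$. Equality holds, because a subgroup covered by $MM'$ meets $M$ in $M$ or in a subgroup covered by $M$, and likewise for $M'$.

Thus $H_i:=\mathrm{rad}^iH$ is the product of the corresponding conjugates of $\mathrm{rad}^iL$. It is normal in $H$, and $H_r=1$ for a constant $r$. Each $H_i/H_{i+1}$ is generated by the images of the conjugates of the atoms of $\mathrm{rad}^iL/\mathrm{rad}^{i+1}L$. These images are atoms or trivial. Using the oracle, we select a direct decomposition from them greedily. We can then compute in $H_i/H_{i+1}$ as an explicit direct product of groups of bounded order.

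*Conditions.* We list conditions on $k$, each of which can be checked with the oracle. For an equality, list the conditions $k_w^{-1}k_{w'}\in cJ$, where $J$ descends from $H$ to $1$ by deleting one factor at a time. For a constraint with first variable $u$ and for each other variable $v$, list the conditions $k_u^{-1}k_v\in J$ in the same way, until $J=x^0_uL(x^0_u)^{-1}$. Then list the constraint itself.

Every condition defines a subalgebra of $H^V$ that is invariant under simultaneous left translation. Given the earlier conditions and the value of its first variable, it depends only on a coset or a tuple with at most $\gamma$ possible values, for a constant $\gamma$.

For $k\in H^V$, let $\Sigma_j$ be the set of assignments in $H_i^Vk$ that satisfy the first $j$ conditions. The group $H_i$ preserves $\Sigma_j$ and acts transitively on the values of any one variable. Fixing the first variable of the next condition and using uniformity, we see that $\Sigma_{j+1}$ is empty or has at least $|\Sigma_j|/\gamma$ elements.

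*Recursion.* We describe a procedure $\mathrm{Test}(i,j,k)$ that decides whether $\Sigma_j\ne\emptyset$. For $i=r$ it checks the conditions directly. For $i<r$, let $E_l$ be the image of $\Sigma_lk^{-1}$ in $(H_i/H_{i+1})^V$. By Lemma 24, $E_l$ is empty or a coset. By uniformity, a non-empty $E_{l+1}$ has index at most $\gamma$ in $E_l$. The call $\mathrm{Test}(i+1,l,ek)$ decides whether $e\in E_l$.

Starting from the whole group $E_0$, we compute the cosets $E_l$ by the subgroup tower method [14]. Suppose that $E_l=e\langle h_1,\dots,h_s\rangle$. If $E_{l+1}$ is non-empty, it contains $e$ times a product of fewer than $\gamma$ of the generators. We try all such products. Once an element is found, we have a membership test for the subgroup of which $E_{l+1}$ is a coset. Schreier's lemma gives generators for this subgroup, and the algorithm of [14] keeps their number polynomial.

Each call makes polynomially many calls at the next level, and there are only $r$ levels. So $\mathrm{Test}(0,j,1)$, with $j$ the total number of conditions, decides the instance in polynomial time. ∎

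**Proof of Theorem 3.** Hardness is Proposition 10. In the tame case, Theorem 20 and Proposition 25 reduce $\mathrm{CSP}(\Delta)$ to $\mathrm{Cyc}^+$. Replacing the relations on a cycle by their fixed pp-definitions gives an instance of $\mathrm{CSP}(\Delta)$ of bounded treewidth. ∎

**Proof of Corollary 4.** The word problem is a special case of the CSP. For the converse in the tame case, note that $K$ is a locally finite normal subgroup, so it is finite. Suitable powers of lifts of the steps then commute and are independent. So $Z$ has finite rank $d$.

A product $S_1\cdots S_n$ maps onto a translate of a box with sides of length $O(n)$. It therefore has $O(n^d)$ elements. We can list them by induction on $n$, using the word problem to remove repetitions. This solves $\mathrm{Cyc}^+$.

Hyperbolic groups contain no infinite torsion subgroup and no $\mathbb Z^2$. The other groups listed have finite virtual cohomological dimension, so they also satisfy the hypothesis. All of them have word problem in P, which also puts the CSP in NP. ∎

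## 8. Tame Templates with Hidden Complexity

We prove Theorem 5 by hiding unique witnesses as linear dependencies. Fortnow and Grochow [11] used such an encoding to relate UP to Simon's problem.

**Proposition 26.** *Consider a polynomial-time verifier for which each string $x$ has at most one witness, a non-zero vector in $\mathbb F_2^{n(|x|)}$ for a polynomial $n$. There is a tame distance template, over a group with word problem in P, whose CSP is polynomial-time Turing equivalent to finding witnesses.*

*Proof.* Let $F$ be the free group on $b,c,t$, and let $F_0=\langle b,c\rangle$. The normal closure of $t$ is freely generated by the elements $hth^{-1}$ with $h\in F_0$. Put $u_h=hth^{-1}-1\in\mathbb F_2[F]$. The augmentation ideal of a free group is a free module on the generators minus one. Hence the elements of $F_0$, together with the elements $gu_h$ for $g\in F$ and $h\in F_0$, form a basis of $\mathbb F_2[F]$. The coordinates of a word can be computed in polynomial time by telescoping.

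Write the string $x$ in the letters $b,c$, and put $u_{x,i}=u_{xcb^i}$. Let $r_x=\sum_i\varepsilon_iu_{x,i}$ if $x$ has the witness $\varepsilon$, and let $r_x=0$ if it has none. Let $A$ be the quotient of $\mathbb F_2[F]$ by the span of all $gr_x$. The group $G=A\rtimes F$ is generated by $b,c,t$ and the class $a\in A$ of $1$.

Call the span of $gu_{x,1},\dots,gu_{x,n(|x|)}$ a *block*. A vector vanishes in $A$ if and only if it has no coordinates outside the blocks and its part in each block is zero or the witness. So the word problem of $G$ is in P.

Let $\Delta$ have the relations for the generators and, for $s\in\{b,c,t\}$, the relation
$$R_s=\{(y,yk,ys,ysk):y\in G,\ k\in\{1,a\}\}.$$
Define $m(x,y,z)$ to be $xy^{-1}z$ if all three arguments agree modulo $A$, to be $z$ if only $x$ and $y$ agree, and to be $x$ otherwise. Each relation has a single shape modulo $A$ and is affine on cosets of $A$. So $m$ is a Maltsev polymorphism, and $\Delta$ is tame by Theorem 6.

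In a connected instance, the images of the variables in $F$ are determined up to translation. What remains is a system of linear equations in $A$, with one unknown bit for each constraint $R_s$. Once the witnesses for the blocks that occur are known, Gaussian elimination solves it.

Conversely, chaining the relations $R_s$ along a word $w$ defines the set of tuples $(y,yk,yw,ywk)$. Start this chain at the pair $(yk,y)$, and multiply its last entry by $w^{-1}$. This defines $y^{-1}y'\in\{1,awaw^{-1}\}$ by a formula of size $O(|w|)$. Taking $w=hth^{-1}$, we can add an arbitrary multiple of $u_h$.

So one instance can ask whether the block of $x$ contains a vector that vanishes in $A$ and has prescribed values in some coordinates. Polynomially many such questions, each prescribing at least one value $1$, find the witness or show that there is none. ∎

**Proof of Theorem 5.** For the first statement, take the prime factorisation of $x$ as its witness.

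For the second, use Simon's oracle [19]. It provides functions $f_n$ on $\mathbb F_2^n$ and vectors $s_n$ such that $f_n(v)=f_n(v')$ if and only if $v-v'\in\{0,s_n\}$. The oracle gives access only to the $f_n$, and $\{1^n:s_n\ne0\}$ is not in BPP relative to it. Apply the construction with $s_n$, when it is non-zero, as the witness of $1^n$. Use words as codes. The label of an element consists of its image in $F$, its coordinates outside the blocks, and the value of $f_n$ on each block where this differs from $f_n(0)$. This is a polynomial-time presentation relative to the oracle. ∎

## 9. Concluding Remarks

Theorem 1 applies to the core of every locally finite transitive template, but the complexity results leave three questions open.

First, Theorem 2 assumes a presentation of the core. We do not know whether a presentation of the original template is enough.

Second, we do not know whether Theorem 3 holds for all locally finite transitive cores. By Theorem 20 only flat instances remain to be handled. With infinite vertex stabilisers, the number of layers in Proposition 25 can grow with the instance.

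Third, one may weaken transitivity to having finitely many orbits of vertices. That class contains all finite structures, so its classification would have to combine the structure found here with the theorem of Bulatov and Zhuk.

## References

[1] L. Babai. Bounded round interactive proofs in finite groups. *SIAM J. Discrete Math.* 5, 1992.

[2] L. Barto and M. Kozik. Absorbing subalgebras, cyclic terms, and the constraint satisfaction problem. *Log. Methods Comput. Sci.* 8(1), 2012.

[3] M. Bodirsky. Cores of countably categorical structures. *Log. Methods Comput. Sci.* 3(1), 2007.

[4] M. Bodirsky, V. Dalmau, B. Martin, A. Mottet, and M. Pinsker. Distance constraint satisfaction problems. *Inform. and Comput.* 247, 2016. arXiv:1004.3842.

[5] M. Bodirsky, B. Martin, and A. Mottet. Discrete temporal constraint satisfaction problems. *J. ACM* 65(2), 2018.

[6] R. Boppana, J. Håstad, and S. Zachos. Does co-NP have short interactive proofs? *Inform. Process. Lett.* 25, 1987.

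[7] A. Bulatov. A dichotomy theorem for nonuniform CSPs. In *FOCS*, 2017.

[8] A. Bulatov. Constraint satisfaction problems over semilattice block Mal'tsev algebras. In *LICS*, 2017.

[9] A. Bulatov and V. Dalmau. A simple algorithm for Mal'tsev constraints. *SIAM J. Comput.* 36, 2006.

[10] A. Bulatov, P. Jeavons, and A. Krokhin. Classifying the complexity of constraints using finite algebras. *SIAM J. Comput.* 34, 2005.

[11] L. Fortnow and J. Grochow. Complexity classes of equivalence problems revisited. *Inform. and Comput.* 209, 2011.

[12] R. Freese and R. McKenzie. *Commutator Theory for Congruence Modular Varieties*. Cambridge University Press, 1987.

[13] E. Frenkel, A. Nikolaev, and A. Ushakov. Knapsack problems in products of groups. arXiv:1408.6509.

[14] M. Furst, J. Hopcroft, and E. Luks. Polynomial-time algorithms for permutation groups. In *FOCS*, 1980.

[15] O. Goldreich, S. Micali, and A. Wigderson. Proofs that yield nothing but their validity. *J. ACM* 38, 1991.

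[16] S. Goldwasser and M. Sipser. Private coins versus public coins in interactive proof systems. In *STOC*, 1986.

[17] A. Myasnikov, A. Nikolaev, and A. Ushakov. Knapsack problems in groups. arXiv:1302.5671.

[18] L. Pieper. Discrete temporal CSPs et al. arXiv:2610.21967, 2026.

[19] D. Simon. On the power of quantum computation. *SIAM J. Comput.* 26, 1997.

[20] D. Zhuk. A proof of the CSP dichotomy conjecture. *J. ACM* 67(5), 2020.
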